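\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\Z{{\mathbb Z}}
\def\C{{\mathcal C}}
\def\K{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\PML{{\mathcal{PML}}}
\def\ep{{\varepsilon}}
\def\reach{\operatorname{reach}}
\def\supp{\operatorname{supp}}

\title{When two handlebody subgroups form an amalgam}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Heegaard splitting determines two handlebody subgroups of a mapping class group, and Minsky asked when they generate their amalgamated product. We define a number $\omega$ from Hempel distances and show that the answer is yes when $\omega$ is below a negative constant and no when $\omega$ is above a positive constant. Between the two there is no effective answer. In every sufficiently large genus the question is algorithmically undecidable, even for splittings with bounded $\omega$, trivially intersecting handlebody subgroups, and arbitrarily large Hempel distance.
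\end{abstract}

\section{Introduction}

Let $S$ be a closed orientable surface of genus $g\ge 2$. Each handlebody $V$ bounded by $S$ gives a {\it handlebody subgroup} $MCG(V)<MCG(S)$, made of the classes that extend over $V$. A Heegaard splitting $M=V_+\cup_S V_-$ gives two of them, $\Gamma_\pm=MCG(V_\pm)$. We say that subgroups $H_1,H_2$ of a group {\it form an amalgam} if the natural surjection
$H_1*_{H_1\cap H_2}H_2\to\langle H_1,H_2\rangle$ is injective. The following question is due to Minsky \cite[Question 5.1]{G}.

\begin{question}\label{question}
For which Heegaard splittings do $\Gamma_+$ and $\Gamma_-$ form an amalgam?
\end{question}

Write $D_\pm$ for the set of meridians of $V_\pm$ in the curve graph $\C(S)$, and $d=d(D_+,D_-)$ for the {\it Hempel distance} \cite{H}. When $d$ is large, $\Gamma_+\cap\Gamma_-$ is finite \cite{N,J}. In that case Ohshika and Sakuma, with Bowditch, proved that the subgroups of $\Gamma_\pm$ acting trivially on $\pi_1(V_\pm)$ generate their free product \cite{OS}. Bestvina and Fujiwara \cite{BF} showed that this fails for the full handlebody subgroups. In genus $5,9,13,\dots$ they found splittings with $d$ arbitrarily large and $\Gamma_+\cap\Gamma_-=1$ whose groups do not form an amalgam. They also gave a sufficient condition for a free product, in terms of coarse fixed sets of torsion elements.

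We answer Question \ref{question} in two parts. For $h\in\Gamma_\pm$ put
$$\reach(h)=d-\tfrac12\, d(D_\mp,hD_\mp).$$
When this number is large, it measures how much of a shortest geodesic from $D_\pm$ to $D_\mp$ is coarsely fixed by $h$. Let $\ell_\pm$ be the largest reach of an element of $\Gamma_\pm\setminus\Gamma_\mp$, or $0$ if none has positive reach. The {\it overlap} of the splitting is
$$\omega=\ell_++\ell_--d.$$
The first result says that outside a bounded window the answer is given by the sign of $\omega$.

\vskip 0.4cm\noindent
{\bf Theorem \ref{threshold}.}
{\it There is a universal constant $K_0$, and for each $g\ge2$ a constant $K(g)$, such that for every Heegaard splitting of genus $g$:
\begin{enumerate}[(1)]
\item if $\omega\le -K_0$ then $\Gamma_+$ and $\Gamma_-$ form an amalgam;
\item if $\omega\ge K(g)$ then they do not.
\end{enumerate}}

One might hope that a finer invariant would settle the remaining cases. Our main result is that no computable one can. Here a splitting is presented by a Heegaard diagram, or by a word for the gluing map.

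\vskip 0.4cm\noindent
{\bf Theorem \ref{main}.}
{\it For every sufficiently large $g$ there is a constant $K'(g)$ with the following property. For any $N>0$, no algorithm decides whether $\langle\Gamma_+,\Gamma_-\rangle=\Gamma_+*\Gamma_-$ for the Heegaard splittings of genus $g$ that satisfy
$$d\ge N,\qquad \Gamma_+\cap\Gamma_-=1,\qquad |\omega|\le K'(g).$$}

In particular, if ZFC is consistent then there are splittings of arbitrarily large distance for which Question \ref{question} cannot be settled in ZFC (Corollary \ref{consequences}). Our lower bound on the genus is not explicit, and we do not know what happens inside the window in small genus.

To prove Theorem \ref{main} we first encode the halting problem in the freeness of tuples in a small cancellation group (Section \ref{small}). We then move it to a wreath product $P<MCG(S)$, where it becomes the question of whether two conjugate finite cyclic groups $A$ and $B=fAf^{-1}$ generate their free product. Finally we find a single handlebody $V_+$, far from the curves that $P$ preserves, with $\langle\Gamma_+,P\rangle=\Gamma_+*_AP$. The splittings are $V_+\cup_S fV_+$, and all relations between their handlebody subgroups come from $\langle A,B\rangle$.

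Several ingredients come from earlier work. Theorem \ref{threshold}(1) is a ping-pong argument in the spirit of \cite{OS} and \cite[Theorem 3.4]{BF}. The idea of pushing a symmetric handlebody along an equivariant pseudo-Anosov element, whose finite symmetries are controlled by its singularities, is from \cite[Section 5]{BF}. Bridson \cite{Br} used virtually special groups and wreath products to bring undecidable problems into mapping class groups. The undecidability of freeness is itself recent: it is proved for pairs of integer matrices in \cite{U}, and for right-angled Artin groups it follows from work of Kazachkov \cite{Ka} (see Remark \ref{kazachkov}). We claim no novelty for that statement, but we include a short independent proof of the version we need.

\section{Preliminaries}

Let $X$ be a connected graph. We write $|x-y|$ for the distance and $(x,y)_w=\frac12(|x-w|+|y-w|-|x-y|)$ for the Gromov product. Given $\delta>0$, we call $X$ {\it $\delta$-hyperbolic} if points of $[w,x]$ and $[w,y]$ at the same distance $t\le (x,y)_w$ from $w$ are always at most $\delta$ apart. Then
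\begin{equation}\label{four}
(x,z)_w\ge\min\{(x,y)_w,(y,z)_w\}-\delta,
\end{equation}
and each side of a geodesic quadrilateral lies within $2\delta$ of the other three.

A set $Y$ is {\it $Q$-quasi-convex} if all geodesics with ends in $Y$ stay within $Q$ of $Y$. If $p$ is a point of such a set nearest to $q$, then
\begin{equation}\label{nearest}
(q,y)_p\le Q+\delta\quad\text{for all } y\in Y.
\end{equation}
Indeed, the point of $[p,q]$ at distance $(q,y)_p$ from $p$ is within $Q+\delta$ of $Y$, and $p$ is a point of $Y$ nearest to it.

An action on $X$ is {\it acylindrical} if for each $\ep$ there are $L(\ep)$ and $N(\ep)$ such that, for any two points at distance at least $L(\ep)$, at most $N(\ep)$ elements move both by at most $\ep$.

The curve graph $\C(S)$ is $\delta$-hyperbolic \cite{MM}, and the set $D$ of meridians of a handlebody is $Q$-quasi-convex \cite{MM.qc}. Both $\delta$ and $Q$ can be taken independent of $S$ \cite{HPW,V}, and we take $Q\ge1$. The stabilizer of $D$ is the handlebody subgroup. The action of $MCG(S)$ on $\C(S)$ is acylindrical \cite{Bo}.

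We use the following standard facts about a pseudo-Anosov element $F$ (see \cite{FLP,Mc,MM}). Its orbits in $\C(S)$ are quasi-geodesics. Its two fixed points in $\partial\C(S)$ have the same stabilizer $E(F)$. The torsion elements of $E(F)$ form a finite group $N(F)$, which acts on the flat structure of $F$ by isometries preserving both foliations. Every other element of $E(F)$ is pseudo-Anosov with the same fixed points as $F$.

Following \cite{BF}, we call $F$ {\it Hempel} for $D$ if for a vertex $o$ the products $(y,F^io)_o$, with $y\in D$ and $i\in\Z$, are bounded. Equivalently, neither fixed point of $F$ in $\partial\C(S)$ is a limit of points of $D$. This holds when the two foliations of $F$ lie outside the closure of $D$ in $\PML(S)$. The reason is that curves converging to a fixed point of $F$ in $\partial\C(S)$ also converge to the corresponding foliation in $\PML(S)$, by \cite{Kl} and unique ergodicity.

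The next lemma is a form of the WPD property of \cite{BF1}.

\begin{lemma}\label{wpd}
Let $F$ be pseudo-Anosov and $o$ a vertex of $\C(S)$. For each $\ep$ there is $L$ such that, if $h\in MCG(S)$ moves two points of $\langle F\rangle o$ at distance at least $L$ by at most $\ep$, then $h\in E(F)$.
\end{lemma}

\begin{proof}
After conjugating by a power of $F$, the two points are $o$ and $F^io$ with $i>0$. By hyperbolicity, $h$ moves each of $o,Fo,\dots,F^io$ by at most some $\ep'$ that does not depend on $i$ or $h$. The sets of elements with this property decrease with $i$, and are eventually finite by acylindricity. So they are eventually constant. The elements of the final set fix the attracting point of $F$.
\end{proof}

\section{Reach and acylindrical actions}\label{reach.section}

In this section a group acts on a $\delta$-hyperbolic graph $X$. We are given non-empty $Q$-quasi-convex sets of vertices $Y_1,Y_2$ and subgroups $H_1,H_2$, where $H_i$ preserves $Y_i$. Put $C=H_1\cap H_2$ and $d=d(Y_1,Y_2)$. As in the introduction, let
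$$\reach(h)=\begin{cases} d-\frac12 d(Y_2,hY_2), & h\in H_1,\\[2pt] d-\frac12 d(Y_1,hY_1), & h\in H_2.\end{cases}$$
Both formulas give $d$ on $C$. Let $\ell_i$ be the maximum of $0$ and the reaches of the elements of $H_i\setminus C$, and let $\omega=\ell_1+\ell_2-d$.

Fix a geodesic $\gamma:[0,d]\to X$ from $p_1\in Y_1$ to $p_2\in Y_2$, and set
$$\phi(z)=(z,p_2)_{p_1}=d-(z,p_1)_{p_2},\qquad c=6Q+16\delta .$$
Thus $\phi(\gamma(t))=t$. Exchanging the indices $1$ and $2$ reverses $\gamma$ and replaces $\phi$ by $d-\phi$, so the following lemma has a counterpart for $H_2$.

\begin{lemma}\label{fix}
Let $h\in H_1$.
\begin{enumerate}[(1)]
\item Suppose $\phi(z)\ge t$ and $\phi(hz)\ge t$ for some $z\in X$ and some $t>Q+2\delta$. Then $h$ moves each point of $\gamma[0,t]$ by at most $c$, and $\reach(h)\ge t-c/2$.
\item If $\reach(h)>c$ then $h$ moves each point of $\gamma[0,\reach(h)-c]$ by at most $c$.
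\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $w=hz$, $p=p_1$ and $p'=hp_1$. Then $(w,p_2)_p\ge t$ and $(w,hp_2)_{p'}\ge t$. By \eqref{nearest} we have $(p_2,p')_p\le Q+\delta$, so \eqref{four} forces $(w,p')_p\le Q+2\delta$. In the same way $(w,p)_{p'}\le Q+2\delta$. These two products add up to $|p-p'|$, which is therefore at most $\rho=2Q+4\delta$.

For $s\le t$, let $u\in[p,w]$ and $u'\in[p',w]$ be the points at distance $s$ from $p$ and $p'$. They are within $\delta$ of $\gamma(s)$ and $h\gamma(s)$ respectively. We have $(u,w)_p=s$ and $(w,u')_p\ge s-\rho$, so $(u,u')_p\ge s-\rho-\delta$. As $|u'-p|\le s+\rho$, this gives $|u-u'|\le 3\rho+2\delta$. Hence $|\gamma(s)-h\gamma(s)|\le 3\rho+4\delta=c$. Taking $s=t$ we get $|p_2-hp_2|\le 2(d-t)+c$, which is the bound on the reach.

(2) Let $\ell=\reach(h)$, and choose $y,z\in Y_2$ with $|y-hz|=2(d-\ell)$. Both $y$ and $hz$ are at distance at least $d$ from $p_1$, so $(y,hz)_{p_1}\ge\ell$. By \eqref{nearest}, $\phi\ge d-Q-\delta$ on $Y_2$. Since $\ell\le d$, it follows from \eqref{four} that $\phi(z)$ and $\phi(hz)$ are both at least $\ell-Q-2\delta$. Now apply (1).
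\end{proof}

\begin{lemma}\label{pingpong}
If $t\ge\ell_1+c$, then every element of $H_1\setminus C$ maps $\{\phi\ge t\}$ into $\{\phi<t\}$. If $t\le d-\ell_2-c$, then every element of $H_2\setminus C$ maps $\{\phi\le t\}$ into $\{\phi>t\}$.
\end{lemma}

\begin{proof}
An element violating the first statement would have reach at least $t-c/2>\ell_1$, by Lemma \ref{fix}(1). The second statement is symmetric.
\end{proof}

\begin{thm}\label{general}
\begin{enumerate}[(1)]
\item If $\omega<-2c$ then $H_1$ and $H_2$ form an amalgam.
\item Suppose the action is acylindrical. There is $K$, depending only on $Q$ and the action, such that if $\omega\ge K$ then $a$ commutes with $(ab)^j$ for some $a\in H_1\setminus C$, $b\in H_2\setminus C$ and $j\ge1$. In particular $H_1$ and $H_2$ do not form an amalgam.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Choose $t$ with $\ell_1+c<t<d-\ell_2-c$. An element of $H_1*_CH_2$ outside $C$ is an alternating product of elements of $H_1\setminus C$ and $H_2\setminus C$. By Lemma \ref{pingpong} and induction, such a product sends $\gamma(t)$ to a point where $\phi\ne t$. So it acts non-trivially.

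(2) Put $\ep=c+4\delta$, $L=L(\ep)$, $N=N(\ep)$, and
$$\kappa=2cN+2\delta+1,\qquad K=2c+2\kappa+L.$$
Since $\ell_1,\ell_2\le d$, both are at least $K$. So they are the reaches of some $a\in H_1\setminus C$ and $b\in H_2\setminus C$. By Lemma \ref{fix}(2), $a$ and $b$ move each point of the segment
$$I=\gamma[d-\ell_2+c,\ \ell_1-c]$$
by at most $c$. The length of $I$ is $\omega-2c\ge 2\kappa+L$.

Let $h=ab$ and $0\le j\le N$. Then $h^j$ moves each point of $I$ by at most $2cN$. Let $v\in I$ be at distance at least $\kappa$ from both ends. In the quadrilateral with opposite sides $I$ and $h^jI$, the point $h^jv$ is more than $2\delta$ from the two short sides. So it is within $2\delta$ of $I$, and $a$ moves it by at most $\ep$. In other words, $h^{-j}ah^j$ moves $v$ by at most $\ep$. There are two such points $v$ at distance $L$, so two of the $N+1$ elements $h^{-j}ah^j$ coincide. Thus $a$ commutes with $(ab)^j$ for some $j\ge1$.

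In $H_1*_CH_2$ the element $(ab)^ja$ has length $2j+1$, while $a(ab)^j$ has length at most $2j$. So this relation does not hold in the amalgam.
\end{proof}

Taking $X=\C(S)$, $Y_1=D_+$ and $Y_2=D_-$ gives our first result.

\begin{thm}\label{threshold}
There is a universal constant $K_0$, and for each $g\ge2$ a constant $K(g)$, such that for every Heegaard splitting of genus $g$:
\begin{enumerate}[(1)]
\item if $\omega\le -K_0$ then $\Gamma_+$ and $\Gamma_-$ form an amalgam;
\item if $\omega\ge K(g)$ then they do not.
\end{enumerate}
\end{thm}

\begin{remark}
For an acylindrical action, only torsion can have large reach. Indeed, suppose $h\in H_1$ moves $\gamma(t)$ by at most $c$. Then $\phi(h^j\gamma(t))\ge t-jc$. If $t$ is large, Lemma \ref{fix}(1) shows that $1,h,\dots,h^{N(c)}$ all move a long initial segment of $\gamma$ by at most $c$, so two of them coincide. For torsion-free $H_1,H_2$ we therefore have $\omega=-d+O(1)$, which recovers the theorem of \cite{OS}.

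In the other direction, suppose $a$ preserves a handlebody $V_1$ but not $V_2$, and $b$ preserves $V_2$ but not $V_1$. Then the splittings $V_1\cup_S\psi V_2$, with $\psi$ commuting with $a$ and $b$, all satisfy $\omega=d-O(1)$.
\end{remark}

\section{Example in a small cancellation group}\label{small}

Call a $k$-tuple in a group {\it free} if the homomorphism from $F_k$ that it defines is injective. Let $\K\subset\mathbb N$ be the halting set, which is recursively enumerable and complete. Mapping classes of a surface with boundary will fix the boundary pointwise.

\begin{prop}\label{tuples}
There are a compact orientable surface $\Sigma$ with one boundary component, an integer $k\ge2$, and a computable sequence of $k$-tuples of non-trivial elements of $MCG(\Sigma)$, whose $n$-th term is free if and only if $n\notin\K$.
\end{prop}

The proof combines Conway's arithmetic coding of register machines \cite{Co}, an HNN extension modelled on that of Aanderaa and Cohen \cite{AC}, and padding as in the Rips construction \cite{R}.

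\subsection{Moves on the integers}

A {\it progression} is a set $e\Z+r$ with $e\ge1$. A {\it move} is a bijection between two progressions of the form $eq+r\mapsto e'q+r'$, where $q\in\Z$.

\begin{lemma}\label{moves}
There are moves $\sigma_0,\dots,\sigma_l$, a progression $E_*$ and a set $\Omega\subset\Z$ such that:
\begin{enumerate}[(a)]
\item for $i\ge1$ and $v$ in the domain of $\sigma_i$, we have $v\in\Omega$ if and only if $\sigma_i(v)\in\Omega$;
\item $0\in\Omega$, and every element of $\Omega$ is obtained from $0$ by a sequence of the moves $\sigma_1,\dots,\sigma_l$;
\item $n\in\K$ if and only if $\sigma_0^n(v)$ is defined and lies in $E_*$ for some $v\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a deterministic register machine \cite{Mi} that, started with $n$ in its first register and the others empty, halts exactly when $n\in\K$. We may assume that it empties its registers before halting. Each instruction either adds $1$ to a register, or tests a register and subtracts $1$ if it is not empty.

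Name the registers by primes $p_1=2,p_2,\dots$ and the states by further primes. Let $q_1$ be the initial state and $q_0$ the halting state. The {\it code} of the configuration with state $q$ and register contents $n_j$ is $q\prod p_j^{n_j}$. Let $e$ be the product of all these primes.

The residue of a code modulo $e$ determines the state and the set of empty registers. So on the non-halting codes in a class $e\Z+r$, one step of the machine is multiplication by a fixed number $\lambda=(q'/q)p_j^{\epsilon}$ with $\epsilon\in\{0,\pm1\}$. The denominator of $\lambda$ divides $e$ and $r$, so multiplication by $\lambda$ is a move with domain $e\Z+r$. An integer in this domain is a code if and only if its image is. Let $\sigma_1,\dots,\sigma_l$ be the inverses of these moves, and let $\Omega$ be the set of codes from which the machine reaches the code $q_0$. Then (a) holds by determinism, and (b) holds with $q_0$ in place of $0$.

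Let $\sigma_0$ be division of even integers by $2$, and let $E_*=e\Z+q_1$. The only code in $E_*$ is $q_1$. So the condition in (c) says that $2^nq_1\in\Omega$, that is, $n\in\K$. Finally, conjugate everything by the translation that takes $q_0$ to $0$.
\end{proof}

\subsection{An HNN extension}

Let $\Psi$ be free on $x,y_1,y_2$, let $J$ be free on $z_0,z_1,z_2$, and let $\Phi=\Psi*J$. Let $\nu:\Psi\to\Z$ be the exponent sum of $x$. Put $\Psi_e=\nu^{-1}(e\Z)$, and $J_w=wJw^{-1}$ for $w\in\Psi$. A progression $E=e\Z+r$ gives a free subgroup of finite rank
$$\Phi_E=\Psi_e*J_{x^r}<\Phi .$$

Write $\sigma_i(e_iq+r_i)=e_i'q+r_i'$ and let $E_i$ be the domain of $\sigma_i$. Fix a basis of each $\Psi_{e_i}$. Define $\alpha_i:\Psi_{e_i}\to\Psi$ and $\beta_i:J\to J$ on basis elements by
$$\alpha_i(u)=x^{e_i'\nu(u)/e_i}\,Y_{i,u},\qquad \beta_i(z_j)=Z_{i,j}.$$
The words $Y_{i,u}$ and $Z_{i,j}$ are chosen as follows. Number all of them together, and fix a large integer $\mu$. The $j$-th word in the list is
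$$y_1y_2^{j\mu+1}\,y_1y_2^{j\mu+2}\cdots y_1y_2^{j\mu+\mu}$$
if it is a $Y$, and the same word in $z_1,z_2$ if it is a $Z$. These words have length greater than $\mu^2$, while a subword that occurs in two different places has length $O(\mu)$. So for large $\mu$, less than half of each factor cancels in a product of two images of basis elements or their inverses, unless the two are mutually inverse. Hence $\alpha_i$ and $\beta_i$ are injective.

Define $\theta_i:\Phi_{E_i}\to\Phi$ to be $\alpha_i$ on $\Psi_{e_i}$, and
$$\theta_i(x^{r_i}zx^{-r_i})=x^{r_i'}\beta_i(z)x^{-r_i'}\qquad(z\in J).$$
It is injective because $\Phi=\Psi*J_{x^{r_i'}}$. Form the HNN extension
$$G=\langle\,\Phi,t_0,\dots,t_l\mid t_iht_i^{-1}=\theta_i(h)\ \text{ for } h\in\Phi_{E_i}\,\rangle .$$

The normal closure $\cN$ of $J$ in $\Phi$ is the free product of the groups $J_w$, $w\in\Psi$. For $h\in\cN$, let $\supp(h)\subset\Z$ be the set of values $\nu(w)$ over the factors $J_w$ that occur in the normal form of $h$.

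\begin{lemma}\label{support}
\begin{enumerate}[(1)]
\item An element $h\in\cN$ lies in $\Phi_E$ if and only if $\supp(h)\subset E$.
\item For $h\in\Phi_{E_i}$, we have $h\in\cN$ if and only if $\theta_i(h)\in\cN$. In that case $\supp\theta_i(h)=\sigma_i(\supp h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\cN$ is the kernel of the retraction $\pi:\Phi\to\Psi$. So $\cN\cap\Phi_E$ is the normal closure of $J_{x^r}$ in $\Phi_E$, which is generated by the groups $J_{ux^r}$ with $u\in\Psi_e$. This proves (1).

The first claim in (2) holds because $\pi\theta_i=\alpha_i\pi$ and $\alpha_i$ is injective. Next, $\theta_i$ embeds $J_{ux^{r_i}}$ in $J_{\alpha_i(u)x^{r_i'}}$, and distinct factors go to distinct factors. So it takes normal forms to normal forms. Finally $\nu(\alpha_i(u)x^{r_i'})=\sigma_i(\nu(ux^{r_i}))$.
\end{proof}

Consider the subgroups
$$T=\langle z_0,t_1,\dots,t_l\rangle,\qquad U_n=t_0^{-n}\,\Phi_{E_*}\,t_0^{n}.$$

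\begin{lemma}\label{meet}
$T\cap U_n\ne1$ if and only if $n\in\K$.
\end{lemma}

\begin{proof}
Suppose $n\in\K$, and let $v\in\Omega$ be as in Lemma \ref{moves}(c). The support of $z_0$ is $\{0\}$. By Lemma \ref{moves}(b) and Lemma \ref{support}, conjugating $z_0$ by a suitable product of $t_1,\dots,t_l$ gives an element $h\in T\cap\cN$ with support $\{v\}$. Then $t_0^nht_0^{-n}$ has support $\{\sigma_0^n(v)\}\subset E_*$. So $1\neq h\in U_n$.

Conversely, let $1\ne h\in T\cap U_n$. Let $\cN_\Omega$ be the subgroup of elements of $\cN$ with support in $\Omega$. It contains $z_0$. So we can write
$$h=h_0t_{i_1}^{\pm1}h_1\cdots t_{i_s}^{\pm1}h_s,\qquad h_j\in\cN_\Omega,\quad i_j\ge1,$$
and we take $s$ minimal. By Lemma \ref{moves}(a) and Lemma \ref{support}(2), any pinch in this word would equal an element of $\cN_\Omega$. So there is no pinch. If $s>0$ then $t_0^nht_0^{-n}$ has no pinch either, and by Britton's lemma it is not in $\Phi$. Hence $s=0$ and $h\in\cN_\Omega$.

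Since $t_0^nht_0^{-n}\in\Phi_{E_*}$, Britton's lemma now shows that $\theta_0^n(h)$ is defined and lies in $\Phi_{E_*}$. By Lemma \ref{support}, every $v$ in the non-empty set $\supp(h)\subset\Omega$ satisfies $\sigma_0^n(v)\in E_*$. So $n\in\K$.
\end{proof}

\subsection{Proof of Proposition \ref{tuples}}

Let $\widehat G=G*_TG'$ be the double of $G$ along $T$, and let $U_n'<G'$ be the copy of $U_n$. By the normal form theorem for amalgams, $U_n*U_n'\to\widehat G$ is injective if and only if $T\cap U_n=1$. Thus a basis of $U_n$ together with its copy gives a homomorphism $\rho_n:F_{k_0}\to\widehat G$ that is injective exactly when $n\notin\K$. The number $k_0$ does not depend on $n$, and $\rho_n$ is computable from $n$.

The group $G$ has one relator for each basis element of each $\Phi_{E_i}$. A presentation of $\widehat G$ is obtained by taking two copies of this presentation, sharing the letters $z_0,t_1,\dots,t_l$. Each relator is cyclically reduced. It consists of one of the long words, or its primed copy, together with a number of letters bounded independently of $\mu$. So pieces have length $O(\mu)$ and relators have length greater than $\mu^2$. For large $\mu$ the presentation satisfies $C'(1/6)$.

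A finitely presented $C'(1/6)$ group is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex \cite{W}. By \cite{A} and \cite{HW}, it follows that a normal subgroup $G_0<\widehat G$ of finite index embeds in a right-angled Artin group. Every right-angled Artin group embeds in $MCG(\Sigma)$ for some $\Sigma$ with one boundary component (see \cite{Ko} and \cite[Section 5]{Br}). Fix such an embedding of $G_0$.

Let $F_k<F_{k_0}$ be the intersection of the kernels of all homomorphisms $F_{k_0}\to\widehat G/G_0$. It has finite index, and every $\rho_n$ maps it into $G_0$. Since $F_{k_0}$ is torsion-free, $\rho_n$ is injective if and only if its restriction to $F_k$ is. The images of a fixed basis of $F_k$ can be rewritten effectively in generators of $G_0$, and this gives the $n$-th tuple. If one of its entries is trivial, which we can check, replace it by a constant tuple with a non-trivial entry. Both are non-free. \qed

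\begin{remark}\label{kazachkov}
Kazachkov \cite[Theorem 7.2]{Ka} gives a right-angled Artin group $\Lambda$ with a finitely generated free subgroup $H$ whose membership problem is undecidable. A basis of $H$ together with $t$ and $wtw^{-1}$ is free in $\Lambda*\langle t\rangle$ exactly when $w\notin H$. This is another route to the undecidability in Proposition \ref{tuples}.
\end{remark}

\section{Examples on $\C(S)$ and proof of the main theorem}

\begin{thm}\label{main}
For every sufficiently large $g$ there is a constant $K'(g)$ with the following property. For any $N>0$, no algorithm decides whether $\langle\Gamma_+,\Gamma_-\rangle=\Gamma_+*\Gamma_-$ for the Heegaard splittings of genus $g$ that satisfy
$$d\ge N,\qquad \Gamma_+\cap\Gamma_-=1,\qquad |\omega|\le K'(g).$$
More precisely, there is a computable sequence of such splittings whose $n$-th term has $\langle\Gamma_+,\Gamma_-\rangle=\Gamma_+*\Gamma_-$ if and only if $n\notin\K$.
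\end{thm}

\subsection{A symmetric handlebody and a wreath product}

Take $\Sigma$ and $k$ from Proposition \ref{tuples}. Let $g_\Sigma$ be the genus of $\Sigma$, put $m=k+1$, and fix primes $p,p'$ with $m<p<p'$.

Let $\bar R$ be a disk with $\bar g$ holes and $r$ marked points, where $\bar g>g_\Sigma+p+p'$ and $0\le r<m$. Choose a properly embedded arc that cuts off a disk $\bar R_0$ with $g_\Sigma$ holes and no marked points. Let $R\to\bar R$ be the cyclic branched cover of degree $m$ whose monodromy is $0$ around the holes of $\bar R_0$, and $1$ around the other holes and the marked points. It is connected, and it is trivial over $\bar R_0$.

The product $V=R\times[0,1]$ is a handlebody of genus
$$g=1+m(\bar g-1)+r(m-1).$$
Since $r(m-1)$ takes every value modulo $m$, all sufficiently large $g$ arise in this way. Let $S=\partial V$ and let $D$ be the set of meridians of $V$. The deck group gives a subgroup $A=\langle a\rangle\cong\Z/m$ of $MCG(V)$. The quotient $\bar S=S/A$ has genus $\bar g$, and $S\to\bar S$ has $2r$ branch points.

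The part of $\bar S$ in $\bar R_0\times[0,1]$ is a copy of $\Sigma$. It lifts to disjoint subsurfaces $\Sigma_i=a^i\Sigma_0$, $i\in\Z/m$. The curves $\partial\Sigma_i$ are pairwise non-isotopic meridians. They form a set $\Delta\subset\C(S)$ of diameter $1$. The mapping class groups of the $\Sigma_i$ generate their direct product \cite{PR}, and $a$ permutes the factors. We obtain a subgroup
$$P=MCG(\Sigma)^m\rtimes A<MCG(S)$$
that preserves $\Delta$.

\begin{lemma}\label{wreath}
Let $f=(f_0,\dots,f_{m-1})\in MCG(\Sigma)^m$ with $f_0=1$ and $f_i\ne1$ for $i\ne0$. Put $B=fAf^{-1}$. Then $A\cap B=1$, and $\langle A,B\rangle=A*B$ if and only if $(f_1,\dots,f_{m-1})$ is free.
\end{lemma}

\begin{proof}
Let $b=faf^{-1}$. Let $\Lambda$ be the kernel of the map $A*B\to\Z/m$ that sends $a$ and $b$ to $1$. It is free with basis $b^ia^{-i}$, $1\le i<m$. It contains the kernel of $A*B\to P$, and it maps into $MCG(\Sigma)^m$. Let $\psi_j:\Lambda\to MCG(\Sigma)$ be the $j$-th coordinate. In $P$ we have $b^ia^{-i}=f\cdot a^if^{-1}a^{-i}$, so
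$$\psi_0(b^ia^{-i})=f_{m-i}^{-1}.$$
In particular $b^i\ne a^i$ for $1\le i<m$. As $a$ and $b$ have the same image in $P/MCG(\Sigma)^m$, this gives $A\cap B=1$.

The formula also shows that $\psi_0$ is injective if and only if $(f_1,\dots,f_{m-1})$ is free. The kernel of $A*B\to P$ is the intersection of the groups $\ker\psi_j=a^j(\ker\psi_0)a^{-j}$. Finitely many non-trivial normal subgroups of a free group have non-trivial intersection. So this kernel is trivial exactly when $\ker\psi_0$ is.
\end{proof}

\subsection{A Hempel element with prescribed symmetries}

The next lemma adapts \cite[Lemmas 5.2 and 5.4]{BF}, which treat unbranched double covers. Its last step is Masur's argument \cite{M}.

\begin{lemma}\label{hempel}
There is a pseudo-Anosov element $F\in MCG(S)$ that commutes with $A$, has $N(F)=A$, and is Hempel for $D$.
\end{lemma}

\begin{proof}
Put $q=4\bar g+2-p-p'$, an even number greater than $2$. By Masur and Smillie \cite{MS}, on a closed surface of genus at least $3$ every list of prong numbers allowed by the Euler--Poincar\'e formula is realized by a pseudo-Anosov map. So there is one on $\bar S$ with three singularities, having $p$, $p'$ and $q$ prongs. Its periodic points are dense. After a conjugation we may assume that the branch points are non-singular and periodic. A power of the map then lifts to a pseudo-Anosov map $F_0$ of $S$ that commutes with $A$, and $A<N(F_0)$.

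The foliations of $F_0$ have $m$ singularities with $p$ prongs and $m$ with $p'$ prongs. All the others have an even number of prongs. Let $h\in N(F_0)$, viewed as an isometry of the flat structure. After composing with an element of $A$, it fixes a $p$-pronged singularity, so $h^p=1$. Since $p$ is a prime larger than $m$, $h$ fixes every $p'$-pronged singularity, so $h^{p'}=1$. Thus $h=1$, and $N(F_0)=A$.

Cut $R$ into hexagons by disjoint essential arcs. Their products with $[0,1]$ are disks, whose boundaries form a pants decomposition of $S$ by meridians. Let $O\subset\PML(S)$ be the open set of laminations whose intersection numbers with the three cuffs of each pair of pants satisfy the strict triangle inequalities. By an outermost arc argument, a meridian either is a cuff, or meets some pair of pants in an essential arc with both ends on one boundary component. In both cases it is not in $O$. So $O$ misses the closure of $D$.

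The multicurve $\beta=\partial R\times\{1/2\}$ is $A$-invariant. It meets each pair of pants in three arcs, one joining each pair of boundary components. So with any positive weights it lies in $O$. Let $\tau$ be the product of the right Dehn twists about its components. Then $\tau$ commutes with $A$. If $\lambda$ is either foliation of $F_0$, then $\tau^j\lambda$ converges in $\PML(S)$ to $\beta$, with each component weighted by its intersection number with $\lambda$. These weights are positive. For large $j$, both foliations of $F=\tau^jF_0\tau^{-j}$ therefore lie in $O$, and $F$ has the required properties.
\end{proof}

\subsection{Pushing the handlebody away from $P$}

Fix $F$ as in Lemma \ref{hempel}. For $e>0$ let $V_+=F^eV$, with group $\Gamma_+$ and meridians $D_+=F^eD$. Note that $A<\Gamma_+$. We apply Section \ref{reach.section} to
$$(Y_1,H_1)=(D_+,\Gamma_+),\qquad (Y_2,H_2)=(\Delta,P).$$
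The symbols $\gamma,p_1,p_2,\phi,\ell_1,\ell_2$ refer to this pair, and we write $d_0=d(D_+,\Delta)$.

\begin{lemma}\label{push}
We have $d_0\to\infty$ as $e\to\infty$. There is a constant $s$ such that for all large $e$,
$$\Gamma_+\cap P=A,\qquad \ell_1,\ell_2\le s,\qquad \langle\Gamma_+,P\rangle=\Gamma_+*_AP .$$
\end{lemma}

\begin{proof}
Pick $o\in\Delta\subset D$. Since $F$ is Hempel, there is a constant $c_0$, independent of $e$, with
$$|y-o|\ge|y-F^eo|+|F^eo-o|-c_0\qquad\text{for all } y\in D_+.$$
We have $|p_1-o|\le d_0+1$, and $d_0\le|F^eo-o|$ because $F^eo\in D_+$. Taking $y=p_1$ gives
$$|p_1-F^eo|\le c_0+1,\qquad d_0\ge|F^eo-o|-c_0-1 .$$
So $d_0\to\infty$. Also $|p_2-o|\le1$, so $\gamma$ lies within a distance $c_1$ of the quasi-geodesic $\langle F\rangle o$, where $c_1$ does not depend on $e$.

Let $L$ be given by Lemma \ref{wpd} for $\ep=c+2c_1$, and put $s=c+L+2c_1$. Suppose $h\in\Gamma_+\cup P$ has reach greater than $s$. By Lemma \ref{fix}(2), it moves two points of $\gamma$ at distance $L+2c_1$ by at most $c$. Hence $h\in E(F)$ by Lemma \ref{wpd}. Now $h$ preserves $D_+$ or $\Delta$, and neither set accumulates on a fixed point of $F$. So $h$ is not pseudo-Anosov, and $h\in N(F)=A$.

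Elements of $\Gamma_+\cap P$ have reach $d_0$. Once $d_0>s$, we conclude that $\Gamma_+\cap P=A$ and $\ell_1,\ell_2\le s$. Once $d_0>2s+2c$, Theorem \ref{general}(1) gives the amalgam.
\end{proof}

The point of the next lemma is that one value of $e$ works for all $f$.

\begin{lemma}\label{pair}
There is a constant $K'$ such that the following holds for all large $e$. Let $f\in P$, put $B=fAf^{-1}$ and $W=\langle A,B\rangle$, and assume $A\cap B=1$. Then the splitting with handlebodies $V_+$ and $V_-=fV_+$ has these properties.
\begin{enumerate}[(1)]
\item $\Gamma_+\cap\Gamma_-=1$.
\item If $f\notin W$ then $\langle\Gamma_+,\Gamma_-\rangle=\Gamma_+*_AW*_B\Gamma_-$.
\item $\langle\Gamma_+,\Gamma_-\rangle=\Gamma_+*\Gamma_-$ if and only if $W=A*B$.
\item $d\ge 2d_0-2s$ and $|\omega|\le K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $f\notin A$ and $\Gamma_-=f\Gamma_+f^{-1}$.

(1) In the Bass--Serre tree of $\Gamma_+*_AP$, the vertices with stabilizers $\Gamma_+$ and $\Gamma_-$ are joined by a path of two edges. The stabilizers of these edges are $A$ and $B$.

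(2) An element of $\Gamma_+*_AW*_B\Gamma_-$ outside $W$ can be written as
$$w_0h_1w_1\cdots h_jw_j,\qquad j\ge1,\quad w_i\in W,\quad h_i\in(\Gamma_+\setminus A)\cup(\Gamma_-\setminus B),$$
where $w_i\notin A$ if it stands between two letters from $\Gamma_+$, and $w_i\notin B$ if it stands between two letters from $\Gamma_-$. Write each letter from $\Gamma_-$ as $fhf^{-1}$ with $h\in\Gamma_+\setminus A$. Between consecutive letters from $\Gamma_+\setminus A$ we then find one of
$$w_i,\qquad f^{-1}w_if,\qquad w_if,\qquad f^{-1}w_i .$$
The first two are not in $A$ by the conditions on $w_i$. The last two are not in $A$ because $f\notin W$. So the element is non-trivial in $\Gamma_+*_AP$.

(3) If $\Gamma_+*\Gamma_-$ injects in $MCG(S)$, then so does its subgroup $A*B$. Conversely, suppose $W=A*B$. Then $A$ and $B$ are not conjugate in $W$, so $f\notin W$. By (2) the group is $\Gamma_+*_A(A*B)*_B\Gamma_-=\Gamma_+*\Gamma_-$.

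(4) For any $f'\in P\setminus A$ we have
\begin{equation}\label{twice}
2d_0-2s\le d(D_+,f'D_+)\le 2d_0+1 .
\end{equation}
The lower bound is $\ell_2\le s$. The upper bound holds because both sets are at distance $d_0$ from $\Delta$. With $f'=f$ this estimates $d$.

Next we estimate $d(D_-,hD_-)$ for $1\ne h\in\Gamma_+$. If $h\in A$, then $f^{-1}hf\in P\setminus A$, so this distance also satisfies the bounds in \eqref{twice}.

Suppose $h\notin A$. Put $u=s+c$, and take $e$ so large that $d_0>2u+\delta$. By \eqref{nearest}, $\phi\le Q+\delta\le u$ on $D_+$. Applying Lemma \ref{pingpong} to $f$ and then to $h$, we find
$$\phi>d_0-u\ \text{ on } D_-,\qquad \phi<u\ \text{ on } hD_- .$$
Let $y\in D_-$ and $y'\in hD_-$. Then $(y,p_1)_{p_2}<u$ and $(y',p_1)_{p_2}>d_0-u>u+\delta$. So $(y,y')_{p_2}<u+\delta$ by \eqref{four}. Also $|y-p_2|\ge d_0$ and $|y'-p_2|>d_0-u$. Therefore
$$|y-y'|>2d_0-3u-2\delta .$$

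So both $d$ and the minimum of $d(D_-,hD_-)$ over $1\ne h\in\Gamma_+$ equal $2d_0+O(1)$, with an error that does not depend on $e$ or $f$. Hence $\ell_+=d_0+O(1)$. Applying $f^{-1}$ to the splitting and repeating the argument with $f^{-1}$ in place of $f$ gives $\ell_-=d_0+O(1)$. Thus $\omega=O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For a given large $g$, fix $V$, $P$ and $F$ as above, and let $K'(g)$ be the constant of Lemma \ref{pair}. Given $N$, fix $e$ so large that Lemma \ref{pair} applies and $2d_0-2s\ge N$. These are finitely many choices, and none of them depends on $n$.

Let $(f_1,\dots,f_k)$ be the $n$-th tuple of Proposition \ref{tuples}, and put
$$f=(1,f_1,\dots,f_k)\in P,\qquad V_-=fV_+ .$$
A word for $f$ in fixed generators of $MCG(S)$ is computable from $n$, and so is a Heegaard diagram of $V_+\cup_SV_-$. By Lemma \ref{wreath}, $A\cap fAf^{-1}=1$. So by Lemma \ref{pair} the splitting has $d\ge N$, $\Gamma_+\cap\Gamma_-=1$ and $|\omega|\le K'(g)$. By the same two lemmas and Proposition \ref{tuples},
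\begin{align*}
\langle\Gamma_+,\Gamma_-\rangle=\Gamma_+*\Gamma_-
&\iff \langle A,fAf^{-1}\rangle=A*fAf^{-1}\\
&\iff (f_1,\dots,f_k)\text{ is free}\\
&\iff n\notin\K .
\end{align*}
Since $\K$ is not recursive, the theorem follows. \qed

\section{Further consequences}

Question \ref{question} can also be read as asking for an abstract isomorphism, and one can ask exactly how hard it is.

\begin{cor}\label{consequences}
Let $g$ be sufficiently large and let $N>0$.
\begin{enumerate}[(1)]
\item The set of Heegaard diagrams of genus $g$ for which $\Gamma_+$ and $\Gamma_-$ do not form an amalgam is recursively enumerable and complete.
\item No algorithm decides, for splittings of genus $g$ and distance at least $N$, whether $\langle\Gamma_+,\Gamma_-\rangle$ is abstractly isomorphic to $\Gamma_+*_{\Gamma_+\cap\Gamma_-}\Gamma_-$.
\item If ZFC is consistent, there is a Heegaard diagram of genus $g$ and distance at least $N$ for which $\Gamma_+$ and $\Gamma_-$ form an amalgam, but ZFC does not prove it.
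\end{enumerate}
\end{cor}

\begin{proof}
(1) The word problem in $MCG(S)$ is solvable. So is membership in $\Gamma_\pm$, since it suffices to check that a complete system of meridians is sent to curves that are trivial in the free group $\pi_1(V_\pm)$. We can therefore search for an alternating product of elements of $\Gamma_+\setminus\Gamma_-$ and $\Gamma_-\setminus\Gamma_+$ that equals $1$. Completeness follows from Theorem \ref{main}.

(2) Handlebody subgroups are finitely generated \cite{Su} and residually finite \cite{Gr}. So $\Gamma_+*\Gamma_-$ has both properties, and is Hopfian. For the splittings of Theorem \ref{main}, an abstract isomorphism therefore exists only when the natural surjection is injective.

(3) By the proof of (1), every failure of the amalgam can be proved by exhibiting a relation. So if ZFC is consistent, the set of $n$ for which it proves that the $n$-th splitting of Theorem \ref{main} gives an amalgam is contained in $\mathbb N\setminus\K$. This set is recursively enumerable, and $\mathbb N\setminus\K$ is not.
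\end{proof}

Our construction needs room for a large cyclic group permuting disjoint subsurfaces, so it leaves the following open.

\begin{question}
Is Question \ref{question} decidable in genus two?
\end{question}

\end{document}
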